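\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\sm}{\wedge}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\gI}{\mathcal{I}_g}
\newcommand{\st}{\;|\;}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Betti numbers of fixed point sets: a converse to Smith theory for compact Lie groups}
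\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group. We determine, up to a common factor, which systems of numbers occur as the total Betti numbers of the fixed point sets of a finite $G$-complex, for all subgroups and all characteristics at once. Apart from continuity, the classical Smith inequalities are the only constraints. When these hold with enough room to spare, the factor can be replaced by a parity condition.

For finite rational $G$-spectra the factor can always be taken to be $2^r$, where $r$ is the rank of $G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
If a compact Lie group $G$ acts on a finite complex $A$, the fixed point sets $A^H$ are not independent of one another. The qualitative question is which of them can be acyclic, and this is answered by the Balmer spectrum. For a torus, Greenlees \cite{tnq4} showed that the rational answer is governed by the Localization Theorem. The same holds for every compact Lie group \cite{Gspc}, and the mod $p$ answer is given in \cite{BGH}.

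The theorems of Floyd and Borel that lie behind these results say more, since they compare the \emph{sizes} of the fixed point sets. This paper answers the corresponding quantitative question. For a finite based $G$-complex $A$ we consider the \emph{Betti function}
$$b_A(H,p)=\dim_{k_p}\widetilde H_*(A^H;k_p),$$
where $H$ is a closed subgroup, $p$ is a prime or $0$, and $k_p$ is the prime field of characteristic $p$. The Balmer spectrum describes where $b_A$ can vanish. We describe the values it can take.

\subsection{Overview}
Write $\sub(G)$ for the space of closed subgroups with the Hausdorff metric, and $\bP$ for the set consisting of the primes and $0$.

\begin{defn}\label{defn:adm}
A function $f:\sub(G)\times\bP\lra\N$ is \emph{admissible} if it satisfies the following conditions.
\begin{itemize}
\item[(C)] Each $f(-,p)$ is conjugation invariant and locally constant, and $f(-,p)=f(-,0)$ for all but finitely many $p$.
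\item[(U)] $f(H,p)\geq f(H,0)$ for all $H$ and $p$.
\item[(F)] $f(L,p)\geq f(K,p)$ whenever $L$ is normal in $K$ of prime index $p$.
\end{itemize}
\end{defn}

Condition (U) comes from the universal coefficient theorem, and (F) is Floyd's inequality. Borel's inequality for torus actions is a formal consequence of the three conditions (Lemma \ref{lem:borel}).

\begin{thm}\label{thm:main}
Let $G$ be a compact Lie group.

(i) The Betti function of a finite based $G$-complex is admissible.

(ii) If $f$ is admissible, there are an integer $n\geq0$ and a finite based $G$-complex $A$ with $b_A=2^nf$.
\end{thm}

Part (i) is classical, and the content is Part (ii). It shows that Smith theory has no further homogeneous inequalities, linear or otherwise, between total Betti numbers.

The factor $2^n$ cannot be omitted. One reason is that $b_A(H,p)$ has the parity of the reduced Euler characteristic of $A^H$, so that every Betti function satisfies
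\begin{itemize}
\item[(P)] $f(H,p)\equiv f(H,0)$, and $f(L,0)\equiv f(K,0)$ if $L$ has index $2$ in $K$, modulo $2$.
\end{itemize}
Except near the boundary of the cone of admissible functions, this is the only reason. In Section \ref{sec:exact} we define a collection of finite partitions of $\sub(G)\times\bP$ into \emph{strata}, such that every admissible function is constant on the strata of one of them. For each partition, (U) and (F) generate a partial order $\preceq$ on the strata, and admissible functions reverse this order.

\begin{thm}\label{thm:exact}
For each of these partitions there is a constant $C$ with the following property. Suppose $f:\sub(G)\times\bP\lra\N$ is constant on strata, that $f\geq C$, and that $f(x)\geq f(y)+C$ whenever $x\prec y$. Then $f$ is the Betti function of a finite based $G$-complex if and only if it satisfies {\rm (P)}.
\end{thm}

The exponent $n$ in Theorem \ref{thm:main} depends on $f$. In the rational setting of \cite{tnq4} it depends only on the rank. Recall that $L$ is \emph{cotoral} in $K$ if it is a normal subgroup and $K/L$ is a torus.

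\begin{thm}\label{thm:rational}
Let $G$ be a compact Lie group of rank $r$. Let $f:\sub(G)\lra\N$ be conjugation invariant and locally constant, with $f(L)\geq f(K)$ whenever $L$ is cotoral in $K$. Then there is a finite rational $G$-spectrum $X$ with
$$\dim_\Q H_*(\Phi^HX)=2^rf(H)\quad\text{for all }H.$$
\end{thm}

The plan of the proofs is as follows. An admissible function is a sum of indicator functions of sets $Z$ closed under specialization. It is therefore enough to find a complex whose Betti function is \emph{constant} on $Z$ and zero elsewhere. The usual generator of the thick tensor ideal of $Z$, a wedge of cells, is of no use for this, because Betti numbers add where the supports of the cells overlap. We imitate a Koszul complex instead. Starting from $S^0$, we repeatedly take the cone on a self map which, in the homology of each fixed point set, is either an isomorphism or zero. Each step removes part of the support and doubles the Betti function on the rest. The main work is to construct these self maps for an arbitrary compact Lie group.

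\subsection{Earlier work}
The classical converses to Smith theory are those of Jones \cite{Jones} and Oliver \cite{Oliver}, which describe the fixed sets of actions on acyclic complexes. The possible supports of Betti functions are known from \cite{tnq4,Gspc,BGH}, and for finite groups from \cite{BS}. Theorem \ref{thm:main} gives another proof that all these supports occur. Kuhn and Lloyd \cite{KL} showed that for finite $p$-groups each chromatic Smith theorem is equivalent to a Floyd inequality between two Morava $K$-theory ranks.

Building complexes as iterated cones on self maps is the method of Hopkins and Smith \cite{HS}. The closest work to ours is that of Burklund, Hausmann, Levy and Meier \cite{BHLM}, who construct periodic self maps of $p$-local $G$-spectra for \emph{finite} $G$ and take iterated cones to find the Balmer spectrum. For finite $G$, stable $p$-local versions of the maps in our Theorem \ref{thm:selfmap} are special cases of \cite[Theorem 1.10]{BHLM}, and the corresponding case of Theorem \ref{thm:main} could be deduced from that result. Our construction is independent of theirs. It is unstable, treats all primes at once and applies to groups of positive dimension, but it says nothing about finite positive chromatic heights.

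In Theorem \ref{thm:rational}, removing one dimension at each step is Kronecker's method for cutting out algebraic sets. The passage to a general group is modelled on the reduction of toral spectra to the normalizer of a maximal torus in \cite[Section 10]{tnq4}.

\subsection{What is not proved}
We do not determine the Betti functions near the boundary of the cone. There the question contains the stable form of the toral rank problem \cite{Halperin}, and we make no progress on that (see Subsection \ref{subsec:boundary}). We do not claim that the factors $2^n$ and $2^r$ are the least possible.

\subsection{Contents}
Section \ref{sec:strata} uses a representation to divide the subgroups into finitely many strata, and Section \ref{sec:smith} recalls the Smith inequalities. Section \ref{sec:selfmaps} constructs the self maps. Theorems \ref{thm:main}, \ref{thm:exact} and \ref{thm:rational} are proved in Sections \ref{sec:koszul}, \ref{sec:exact} and \ref{sec:rational}. Section \ref{sec:examples} makes the answer explicit for some groups of rank one.

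\subsection{Notation and conventions}
All subgroups are closed. We write $K^0$ for the identity component of $K$ and $W_G(K)=N_G(K)/K$ for its Weyl group. Representations are finite dimensional and orthogonal, and $S^V$ is the one point compactification of $V$. For $p\in\bP$ and $m\geq1$, the condition $p\nmid m$ includes the case $p=0$.

Homology is reduced. A \emph{complex} is a based $G$-space of the $G$-homotopy type of a finite based $G$-CW complex. By equivariant triangulation \cite{Illman}, compact smooth based $G$-manifolds are complexes, and complexes are closed under smash products, restriction to subgroups and passage to fixed points with their Weyl group actions. Smashing with a representation sphere does not change a Betti function. A finite rational $G$-spectrum is a small object in the homotopy category of rational $G$-spectra.

\section{Strata}\label{sec:strata}
A representation can only distinguish finitely many conjugacy classes of subgroups. This lets us run finite inductions for groups of positive dimension.

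\subsection{Saturated subgroups}
Fix a representation $U$ of $G$ with $U^G\neq0$. For a subgroup $H$, let $\overline H$ be the subgroup fixing $U^H$ pointwise. Then $H\subseteq\overline H$ and $U^H=U^{\overline H}$, and the operation preserves inclusions and commutes with conjugation. We call $K$ \emph{$U$-saturated} if $\overline K=K$. Isotropy groups of points of $U$ are saturated, and so are intersections of saturated subgroups.

\begin{lemma}\label{lem:sat}
There are finitely many conjugacy classes of $U$-saturated subgroups. If $K$ is saturated then $W_G(K)$ acts faithfully on $U^K$. If $H$ is a saturated proper subgroup of $K$ then $\dim U^H>\dim U^K$.
\end{lemma}

\begin{proof}
A spanning sequence for $U^H$ is a point of $U^{\oplus\dim U}$ with isotropy group $\overline H$, and a representation has finitely many orbit types. The other statements hold because a saturated subgroup is determined by its fixed subspace.
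\end{proof}

\begin{lemma}\label{lem:cts}
A conjugation invariant function $f$ on $\sub(G)$ is locally constant if and only if there is a representation $U$ with $f(H)=f(\overline H)$ for all $H$.
\end{lemma}

\begin{proof}
By the Montgomery--Zippin theorem \cite[II.5.6]{Bredon}, a subgroup close to $K$ is conjugate to a subgroup $H\subseteq K$ which is close to $K$. A unit vector in $U^H$ is then moved only slightly by each element of $K$, so its average over $K$ is non-zero. Hence no such vector is orthogonal to $U^K$, so that $U^H=U^K$ and $\overline H=\overline K$. This proves one implication.

Conversely, suppose $f$ is locally constant, and use a bi-invariant metric on $G$. Since $\sub(G)$ is compact, there is an $\epsilon>0$ such that $f$ agrees on any two subgroups at distance at most $\epsilon$. Cover $G$ by $M$ closed sets of diameter at most $\epsilon/2$. For every $H$, the closed ball of radius $\epsilon/2$ about $1$ has Haar measure at least $1/M$ in $H$.

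Choose a continuous function $G\lra[0,1]$ which is $1$ on this ball and $0$ at distance at least $\epsilon$ from $1$. By the Peter--Weyl theorem it is within less than $1/2M$ of a function $\psi$ whose right translates, together with the constants, span a finite dimensional space $U$. The function $\psi_H(g)=\int_H\psi(gh)\,dh$ lies in $U^H$. It exceeds $1/2M$ at $g=1$, and is less than $1/2M$ if $d(g,H)\geq\epsilon$. As $\psi_H$ is constant on $\overline H$, the subgroups $H$ and $\overline H$ are within distance $\epsilon$.
\end{proof}

If $U$ has this property for $f$, so does any larger representation.

\subsection{Complexes with saturated isotropy}
A \emph{$U$-complex} is a complex with a finite $G$-CW model all of whose isotropy groups are $U$-saturated. For such a model
$$A^H=A^{\overline H}\quad\text{for all }H.$$
The class of $U$-complexes is closed under wedges, mapping cones and smashing with $S^1$ or $S^U$. Every subgroup is an isotropy group in some representation \cite[0.5.2]{Bredon}, so every complex is a $U$-complex for some $U$.

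\section{The Smith inequalities}\label{sec:smith}
For completeness we record the necessity of our conditions, and their relation to the Localization Theorem.

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Choose $U$ so that $A$ is a $U$-complex. Then $b_A(-,p)$ is locally constant by Lemma \ref{lem:cts}. By Lemma \ref{lem:sat} only finitely many homotopy types occur among the $A^H$, so their homology has torsion at only finitely many primes. This gives (C), and (U) is the universal coefficient theorem. Condition (F) is Floyd's inequality \cite{Floyd} for the action of $K/L$ on $A^L$.
\end{proof}

Condition (P) holds for $b_A$ because an involution of a finite complex has a fixed set with the same Euler characteristic modulo $2$.

\begin{lemma}\label{lem:borel}
Let $f$ be admissible and $L$ normal in $K$. Then $f(L,p)\geq f(K,p)$ if $K/L$ is a finite $p$-group, and for every $p\in\bP$ if $K/L$ is a torus.
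\end{lemma}

\begin{proof}
The first case follows by applying (F) along a composition series. In the second, let $p$ be a prime and let $K_j/L$ be the $p^j$-torsion subgroup of $K/L$. The $K_j$ converge to $K$, so $f(L,p)\geq f(K_j,p)=f(K,p)$ for large $j$. Taking $p$ large gives the case $p=0$.
\end{proof}

In particular the hypotheses of Theorem \ref{thm:rational} hold for $b_A(-,0)$.

\section{Self maps}\label{sec:selfmaps}
Here we construct a self map which is an isomorphism on the homology of one stratum and zero on all the others. We first construct it on the $K$-fixed points, equivariantly for the Weyl group, and then extend.

Throughout the section $m\geq1$ is an integer. If $W$ is a compact Lie group, we call a $W$-complex $B$ \emph{free away from $m$} if $B^J$ is $\Fp$-acyclic for every prime $p\nmid m$ and every non-trivial finite $p$-subgroup $J$ of $W$. This property is inherited by the smash product of $B$ with any $W$-complex.

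\subsection{A bound for Borel cohomology}

\begin{lemma}\label{lem:cd}
Let $B$ be a $W$-complex which is free away from $m$. Suppose $H^i(B;\Fp)=0$ for all $i>d$ and all primes $p$. Then the Borel cohomology $H^i_W(B;M)$ vanishes for $i>d$ and every finitely generated $\Z[1/m]$-module $M$ with an action of $\pi_0W$.
\end{lemma}

\begin{proof}
Fix a prime $p\nmid m$, and suppose first that $M$ is a finite $p$-group.

Assume $W$ is a finite $p$-group. The singular set of $B$ is a union of $\Fp$-acyclic subcomplexes $B^J$ whose intersections are of the same form, so it is $\Fp$-acyclic. The mod $p$ chains on $B$ are therefore equivalent to a bounded complex of free $\Fp W$-modules. Free $\Fp W$-modules are injective, so we may split off a contractible summand to leave a complex which is zero above degree $d$. This proves the vanishing when $pM=0$, and hence for all finite $p$-groups $M$.

For general $W$, let $T$ be a maximal torus and let $P/T$ be a Sylow $p$-subgroup of $N_W(T)/T$. The Euler characteristic of $W/P$ is prime to $p$, so restriction to $P$ is injective by the transfer \cite{BG}. For large $j$ there are finite $p$-subgroups $P_j\subset P_{j+1}\subset\cdots$ of $P$ which map onto $P/T$ and meet $T$ in its $p^j$-torsion. The maps $P/P_j\lra P/P_{j+1}$ are $p$th power maps of a torus, so they are zero in reduced mod $p$ homology. The Serre spectral sequence shows that the Borel homology for $P$, with coefficients in the Pontrjagin dual of $M$, is the colimit of that for the $P_j$. Dualizing gives $H^i_P(B;M)=\lim_jH^i_{P_j}(B;M)$, and this is zero for $i>d$.

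Finally let $M$ be arbitrary. Multiplication by $p$ on $M$ has finite kernel and cokernel, so by what we have proved it is surjective on $H^i_W(B;M)$ for $i>d$. This holds for all primes $p\nmid m$. Since the group is finitely generated over $\Z[1/m]$, it is zero.
\end{proof}

\subsection{The map on a single stratum}

\begin{prop}\label{prop:free}
Let $E$ be a faithful representation of $W$ of dimension $e\geq1$, and let $B$ be a $W$-complex which is free away from $m$. Then there are integers $n,q,N\geq1$ and a $W$-map
$$g:B'\sm S^{Ne}\lra B'\sm S^{NE},\qquad B'=B\sm S^{nE}\sm S^q,$$
with the following properties.

(i) Every point with non-trivial isotropy is sent to the base point.

(ii) In $k_p$-homology, $g$ is an isomorphism if $p\nmid m$ and is zero if $p\mid m$.

\noindent With $n$ and $q$ fixed, $N$ may be taken arbitrarily large.
\end{prop}

\begin{proof}
Let $h$ be the dimension of a finite CW model of the underlying space of $B$, and take $n>h+e$. Let $F\subset\Hom(E,\R^n)\cong nE$ be the Stiefel manifold of isometric embeddings. It is $(n-e-1)$-connected, and $W$ acts freely on it because $E$ is faithful. Let $D\subset S^{nE}$ be the complement of an invariant open tubular neighbourhood of $F$. We have a cofibre sequence
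$$D\lra S^{nE}\stackrel{c}\lra F^\nu,$$
where the Thom space $F^\nu$ of the normal bundle is free away from its base point. By Alexander duality, $D$ has no cohomology above degree $ne-n+e-1$. Hence $B\sm D$ has no cohomology above degree $ne-2$, with coefficients in any field.

Consider $Y=\Sigma^\infty(B\sm S^{nE})[1/m]$ as a spectrum with a $W$-action. Its homotopy groups are finitely generated $\Z[1/m]$-modules, and they vanish below degree $ne$. Lemma \ref{lem:cd} gives
$$H^j_W(B\sm D;\pi_jY)=H^{j-1}_W(B\sm D;\pi_jY)=0\quad\text{for all }j.$$
By the Postnikov tower of $Y$, every homotopy equivariant map $B\sm D\lra Y$ is null. The localization map $B\sm S^{nE}\lra Y$ therefore factors homotopy equivariantly through $B\sm F^\nu$.

Now $B\sm F^\nu$ is a finite free complex. A homotopy equivariant map from it to $Y$ is therefore represented, after multiplication by a power of $m$ and suspension by a trivial representation, by a $W$-map of spaces. For large $q$ we obtain a $W$-map
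$$\rho:B\sm F^\nu\sm S^q\lra B\sm S^{nE}\sm S^q$$
such that $\rho\circ(1\sm c\sm1)$ is non-equivariantly stably homotopic to $m^k$. We may suppose $k\geq1$.

The vector bundle $F\times_WE$ lies over the closed manifold $F/W$. The group $J(F/W)$ of stable fibre homotopy classes of vector bundles is finite \cite{Atiyah}. So for some $N\geq1$, after increasing $q$, there is an equivariant fibrewise based homotopy equivalence
$$F\times(S^q\sm S^{Ne})\lra F\times(S^q\sm S^{NE})$$
over $F$. It induces a $W$-map
$$j:F^\nu\sm S^q\sm S^{Ne}\lra F^\nu\sm S^q\sm S^{NE}.$$
Since $F$ is connected, the Thom isomorphism shows that $j$ is $\pm1$ in homology, once the two sides are identified by suspension.

Let $g$ be the composite of $c$, $j$ and $\rho$, each smashed with the appropriate identity maps. It factors through a complex which is free away from the base point, so (i) holds. It is $\pm m^k$ in homology, so (ii) holds. Iterating $g$ replaces $N$ by any multiple and preserves both properties.
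\end{proof}

\subsection{Extension to the other strata}

\begin{thm}\label{thm:selfmap}
Let $A$ be a $U$-complex and $K$ a $U$-saturated subgroup, and put $e=\dim U^K$. Suppose the $W_G(K)$-complex $A^K$ is free away from $m$. Then there are integers $n,q,N$ and a $G$-map
$$\phi:A'\sm S^{Ne}\lra A'\sm S^{NU},\qquad A'\simeq A\sm S^{nU}\sm S^q,$$
such that $\phi^H$ is an isomorphism in $k_p$-homology if $\overline H$ is conjugate to $K$ and $p\nmid m$, and is zero in $k_p$-homology in all other cases.
\end{thm}

\begin{proof}
By Lemma \ref{lem:sat} we may apply Proposition \ref{prop:free} to $W=W_G(K)$, $E=U^K$ and $B=A^K$. Take for $A'$ a finite $G$-CW model of $A\sm S^{nU}\sm S^q$ with saturated isotropy. Then $(A')^K\simeq B'$, and an equivariant homotopy equivalence preserves singular sets, so we may regard $g$ as a map
$$(A'\sm S^{Ne})^K\lra(A'\sm S^{NU})^K.$$
We arrange that $N$ exceeds the dimension of the space $A'$.

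The cells of $A'\sm S^{Ne}$ whose isotropy is not subconjugate to $K$ form a subcomplex, and on this we take $\phi$ to be constant. Adjoin the cells of type $G/K$. A $G$-map on these is the same as a $W$-map on their $K$-fixed points, and by property (i) we may use $g$.

The remaining cells have the form $G/H\times D^j$, where $H$ is a saturated proper subgroup of $K$ and $j<N+Ne$. By Lemma \ref{lem:sat}, $\dim U^H\geq e+1$, so that $(A'\sm S^{NU})^H$ is $(Ne+N-1)$-connected. Thus $\phi$ extends over these cells.

The source and target have saturated isotropy, so $\phi^H=\phi^{\overline H}$ and we may suppose $H$ is saturated. If $H$ is not subconjugate to $K$ then $\phi^H$ is constant. If $H=K$ then $\phi^H=g$. If $H$ is a proper subgroup of $K$, the source of $\phi^H$ has dimension less than $Ne+N$ and the target has no homology in these degrees.
\end{proof}

\section{Koszul complexes}\label{sec:koszul}
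We now take iterated cones. Call a subset $Z\subseteq\sub(G)\times\bP$ \emph{admissible} if its indicator function $\one_Z$ is. A function $f$ is \emph{$U$-constructible} if it is conjugation invariant and $f(H,p)=f(\overline H,p)$ for all $H$ and $p$. By (C) and Lemma \ref{lem:cts}, every admissible function is $U$-constructible for some $U$.

\begin{thm}\label{thm:koszul}
Let $n$ be the number of conjugacy classes of $U$-saturated subgroups. Let $Z$ be an admissible set with $\one_Z$ being $U$-constructible. Then there is a $U$-complex $A_Z$ with
$$b_{A_Z}=2^n\one_Z.$$
Moreover there are a representation $V$ and a $G$-map $\eta:S^V\lra A_Z$ such that $\eta^H$ is injective in $k_p$-homology for every $(H,p)\in Z$.
\end{thm}

\begin{proof}
List the saturated subgroups up to conjugacy as $K_1,\ldots,K_n$, so that $j<i$ whenever $K_i$ is conjugate to a proper subgroup of $K_j$. Put
$$Z_i=Z\cup\{(H,p)\st\overline H\text{ is conjugate to }K_j\text{ for some }j>i\}.$$
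We construct $U$-complexes $A_i$ with Betti function $2^i\one_{Z_i}$, together with maps from representation spheres which are injective in homology on $Z_i$. We begin with the identity map of $A_0=S^0$.

Suppose $A_{i-1}$ has been constructed, and write $K=K_i$. If $(K,0)\in Z$ then $Z_i=Z_{i-1}$ by (U), and we take $A_i=A_{i-1}\vee A_{i-1}$.

Otherwise, by (C), only finitely many primes $p$ have $(K,p)\in Z$. Let $m$ be their product. We claim $A_{i-1}^K$ is free away from $m$. Suppose $J/K$ is a non-trivial finite $p$-subgroup of $W_G(K)$ and $A_{i-1}^J$ is not $\Fp$-acyclic, so that $(J,p)\in Z_{i-1}$. Since $\overline J$ contains $K$ properly, it is conjugate to $K_j$ for some $j<i$, and hence $(J,p)\in Z$. By Lemma \ref{lem:borel}, $(K,p)\in Z$, so $p\mid m$. This proves the claim.

Let $A_i$ be the mapping cone of the map $\phi$ given by Theorem \ref{thm:selfmap}. The source and target of $\phi$ both have Betti function $2^{i-1}\one_{Z_{i-1}}$. In homology, $\phi$ is an isomorphism on $Z_{i-1}\setminus Z_i$ and zero on $Z_i$. Hence $A_i$ has Betti function $2^i\one_{Z_i}$. The target of $\phi$ is a suspension of $A_{i-1}$ by a representation, and its inclusion in $A_i$ is injective in homology on $Z_i$. This supplies the new map from a sphere.

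Finally take $A_Z=A_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Choose $U$ so that $f$ is $U$-constructible. The sets $Z(j)=\{f\geq j\}$, for $j\geq1$, are admissible and have $U$-constructible indicator functions. Only finitely many are non-empty, and $f=\sum_j\one_{Z(j)}$. Take $A=\bigvee_jA_{Z(j)}$.
\end{proof}

\begin{cor}
Let $x_1,\ldots,x_k\in\sub(G)\times\bP$ and $c_1,\ldots,c_k\in\R$. The inequality $\sum_ic_ib_A(x_i)\geq0$ holds for all complexes $A$ if and only if $\sum_{x_i\in Z}c_i\geq0$ for all admissible sets $Z$.\qed
\end{cor}

\section{Exact values}\label{sec:exact}
To remove the factor $2^n$ we identify the group generated by the Betti functions. The rest is the usual conductor argument for a semigroup of lattice points.

\subsection{The partitions}
Fix a representation $U$ and a finite set $\Pi$ of primes. We require that $\Pi$ contain all the primes at which $H_*((G/K)^H;\Z)$ has torsion, for $U$-saturated $H$ and $K$. There are finitely many such primes.

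Two pairs $(H,p)$ and $(H',p')$ lie in the same \emph{stratum} if $\overline H$ is conjugate to $\overline{H'}$, and either $p=p'\in\Pi$ or neither of $p,p'$ lies in $\Pi$. The set $\cS$ of strata is finite, and we regard $\Z^{\cS}$ as a group of functions on $\sub(G)\times\bP$. Every admissible function lies in $\Z^\cS$ for large enough $U$ and $\Pi$.

Let $\preceq$ be the preorder on $\cS$ generated by $(H,p)\preceq(H,0)$, and by $(L,p)\preceq(K,p)$ when $L$ is normal in $K$ of prime index $p$. It is a partial order, because along a cycle the conjugacy class of $\overline H$ must be constant. The admissible functions in $\Z^\cS$ are exactly the non-negative order reversing functions, and the admissible sets made of strata are exactly the down-sets.

\subsection{The group generated by Betti functions}
Let $M$ be the set of Betti functions lying in $\Z^\cS$. It is closed under addition, since we may take wedges.

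\begin{lemma}\label{lem:group}
The group generated by $M$ consists of the functions in $\Z^\cS$ satisfying {\rm (P)}.
\end{lemma}

\begin{proof}
Call the group $\langle M\rangle$. Its elements satisfy (P).

Let $Z$ be a down-set, and consider the map $\eta$ of Theorem \ref{thm:koszul}. In homology it has rank one on $Z$ and rank zero elsewhere, so its cone has Betti function $1+2^n\one_Z-2\cdot\one_Z$. Hence $2\cdot\one_Z\in\langle M\rangle$. The functions $\one_Z$ span $\Z^\cS$, so $2\Z^\cS\subseteq\langle M\rangle$.

Now let $f\in\Z^\cS$ satisfy (P). If $f$ is not even, choose a saturated subgroup $K$ which is maximal among those with $f(K,0)$ odd. If $W_G(K)$ had a subgroup $J/K$ of order $2$, then $f(\overline J,0)=f(J,0)$ would be odd, contrary to maximality. Thus $W_G(K)$ is finite of odd order. The Betti function of $G/K_+$ lies in $M$, by our requirement on $\Pi$. It takes the odd value $|W_G(K)|$ at $K$, and it vanishes at subgroups not subconjugate to $K$. We subtract it from $f$ and repeat. After finitely many steps we reach an even function.
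\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We have seen that (P) is necessary. For the converse, note that $2^n\Z^\cS\subseteq\langle M\rangle$. The image of $M$ in the finite group $\langle M\rangle/2^n\Z^\cS$ is a generating submonoid, so it is the whole group. Choose a representative in $M$ for each element of this group, and let $C$ be the largest value taken by any of the representatives.

Suppose $f$ satisfies the hypotheses and (P). By Lemma \ref{lem:group} there is a representative $b$ with $f-b=2^nf'$ and $f'\in\Z^\cS$. Since $0\leq b\leq C$, the function $f'$ is non-negative and order reversing. It is therefore a sum of indicator functions of down-sets, and $2^nf'\in M$ by Theorem \ref{thm:koszul}. Hence $f\in M$.
\end{proof}

\section{Rational spectra}\label{sec:rational}
In this section all spectra and homology groups are rational. We improve on Section \ref{sec:koszul} by removing all unwanted subgroups of a given dimension in one step. This is straightforward for subgroups of an abelian normal subgroup, and the general case can be reduced to that one.

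Following \cite{tnq4}, we write $\gI(Y)=\{H\st\Phi^HY\not\simeq0\}$ for the geometric isotropy of $Y$, and $\Lambda(K)$ for the set of subgroups cotoral in $K$. We use two standard facts.

The first is tom Dieck's description of the rational Burnside ring \cite[Chapter IV]{tD}. For a compact Lie group $N$, taking degrees on fixed points identifies $[S^0,S^0]^N$ with the ring of conjugation invariant, locally constant functions $\sub(N)\lra\Q$ which agree on $L$ and $K$ whenever $L$ is cotoral in $K$.

The second is finite localization \cite[Section 3.3]{HPS}. For a finite spectrum $F$ there is a map $E_F\lra S^0$ such that $E_F$ lies in the localizing ideal generated by $F$ and the cofibre is annihilated by $F$. Hence the map is an equivalence on $\Phi^H$ for $H\in\gI(F)$, and $\Phi^HE_F\simeq0$ for all other $H$.

\subsection{Subgroups of an abelian normal subgroup}
Let $\Gamma$ be a compact Lie group with an abelian normal subgroup $A$ of finite index. A subset of $\sub(A)$ is \emph{finitely generated} if it is $\Gamma$-invariant and is a finite union of sets $\Lambda(K)$. Such a set is the geometric isotropy of a finite $\Gamma$-spectrum. Indeed we may take a wedge of the basic cells $\Gamma_+\sm_Ke_KS^0$ of \cite{tnq4}, where $e_K$ is the idempotent supported on the subgroups of $K$ that map onto $\pi_0K$.

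\begin{lemma}\label{lem:cut}
Let $Y$ be a finite $\Gamma$-spectrum. Suppose $Z\subseteq\gI(Y)$ are finitely generated subsets of $\sub(A)$, and that all members of $\gI(Y)\setminus Z$ have dimension at most $i$.

(i) There are a complex representation $V$ of $\Gamma$ and a map $\phi:Y\lra Y\sm S^V$ such that each $\Phi^B\phi$ is either an equivalence or zero. The set $Z_1$ of those $B\in\gI(Y)$ for which it is zero is finitely generated and contains $Z$, and all members of $Z_1\setminus Z$ have dimension less than $i$.

(ii) If $i=0$ then $Y\simeq Y'\vee Y''$, with $\gI(Y')=Z$ and $\gI(Y'')\cap Z=\emptyset$.
\end{lemma}

\begin{proof}
The members of $\gI(Y)\setminus Z$ of dimension $i$ are cotorally maximal in $\gI(Y)$, so they form a finite $\Gamma$-invariant set $K_1,\ldots,K_l$. Let $Z''=\bigcup_j\Lambda(K_j)$. Let $Z'$ be the union of the sets $\Lambda(K')$, where $K'$ runs through the maximal elements of $Z$ and the maximal elements of $\gI(Y)$ other than the $K_j$. Then $\gI(Y)=Z'\cup Z''$ and $Z\subseteq Z'$, and no $K_j$ lies in $Z'$.

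Suppose $B\in\Lambda(K_j)\cap\Lambda(K')$. If $K_j\cap K'$ had dimension $i$, then $K_j=BK_j^0$ would be contained in $K'$. Since $K'/B$ is a torus, $K_j$ would be cotoral in $K'$, which is not the case. So $\dim(K_j\cap K')<i$ for every pair with $\Lambda(K_j)\cap\Lambda(K')\neq\emptyset$.

For each such pair, choose a character $\chi$ of $A$ which is trivial on $K_j\cap K'$ and non-trivial on each of $K_1,\ldots,K_l$. This is possible because a finitely generated abelian group is not a finite union of subgroups of smaller rank. Let $V_0$ be the sum of the representations of $\Gamma$ induced from these characters. Then $V_0^{K_j}=0$ for all $j$, and $V_0^B\neq0$ for all $B\in Z'\cap Z''$.

Let $E'\lra S^0$ and $E''\lra S^0$ be the maps given by finite localization for $Z'$ and $Z''$. The map
$$(E'\sm Y)\vee(E''\sm Y)\lra Y$$
becomes an equivalence after smashing with $S^{\infty V_0}$, as one sees on geometric fixed points. If $i=0$ there are no pairs, so $V_0=0$ and $Z'=Z$. This proves (ii).

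In general, let $\epsilon$ be the idempotent self map of $Y\sm S^{\infty V_0}$ which projects onto the second summand. Since $Y$ is small, the composite of $Y\lra Y\sm S^{\infty V_0}$ with $\epsilon$ factors through $Y\sm S^{kV_0}$ for some $k$. Compose with the inclusion of $S^{kV_0}$ in $S^V$, where $V=(k+1)V_0$, to obtain $\phi$.

If $V_0^B\neq0$ then $\Phi^B\phi=0$. If $V_0^B=0$ then $\Phi^B\phi=\Phi^B\epsilon$, which is the identity for $B\in Z''$ and zero otherwise. Therefore
$$Z_1=Z'\cup\{B\in Z''\st V_0^B\neq0\}.$$
This contains $Z$ and none of the $K_j$. For a character $\chi$, any $B\in\Lambda(K_j)$ contained in $\ker\chi$ is cotoral in $B\cdot(K_j\cap\ker\chi)^0$. There are finitely many subgroups of this form, and they lie in $\Lambda(K_j)$ and in $\ker\chi$. Hence $Z_1$ is finitely generated.
\end{proof}

\subsection{Blocks}
We return to an arbitrary $G$, with Lie algebra $\fg$. Fix a representation $U$ as in Section \ref{sec:strata}. Put $U'=\End(U\otimes\C)\oplus\fg$, and write $H\mapsto\widehat H$ for saturation with respect to $U'$.

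Given $H$, choose a maximal torus $S$ of its centralizer and put $D=\widehat{HS}$. The conjugacy class of $D$ depends only on that of $H$, and finitely many classes arise. We have $\fg^D=\fg^{HS}=\fs$, the Lie algebra of $S$. Thus $S$ is the identity component of the centre of $D$, and $D$ has finite index in $N=N_G(D)$. For such a subgroup $D$, define
$$\Omega=\{H\subseteq D\st\widehat{HS}=D\}.$$
If $H\in\Omega$ then $\fg^{HS}=\fs$, so $S$ is a maximal torus of the centralizer of $H$. Consequently every subgroup of $G$ is conjugate to a member of $\Omega$ for exactly one conjugacy class of $D$.

\begin{lemma}\label{lem:omega}
Let $D'$ be the closure of the commutator subgroup of $D$.

(i) If $H\in\Omega$ then $U^H=U^{HD'}$.

(ii) There is an idempotent $e\in[S^0,S^0]^N$ with $\gI(eS^0)=\Omega$.
\end{lemma}

\begin{proof}
(i) The space $U^H\otimes\C$ is a sum of lines invariant under $S$, and hence under $HS$. The orthogonal projection onto such a line is fixed by $HS$, and so by $D$. Thus $D$ acts on the line through a character.

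(ii) The set $\Omega$ is $N$-invariant. It is defined by the conditions $H\subseteq D$ and $\dim((U')^S)^H=\dim(U')^D$, so it is open and closed in $\sub(N)$. Suppose $L$ is cotoral in $K\subseteq N$. Then $L\subseteq D$ if and only if $K\subseteq D$, since $N/D$ is finite. The group $K$ acts trivially on an invariant complement $\fm$ to the Lie algebra of $L$ in that of $K$, and $K$ is generated by $L$ and $\exp\fm$. If either $L$ or $K$ lies in $\Omega$, its fixed space in the Lie algebra $\fd$ of $D$ is $\fd^D=\fs$, because $S$ is central in $D$. Then $\fm\subseteq\fs$ and $KS=LS$, so both lie in $\Omega$. The indicator function of $\Omega$ is therefore an element of the Burnside ring.
\end{proof}

Put $\Gamma=N/D'$ and $A=D/D'$, so that $\dim A\leq r$. Define an exact functor from finite $\Gamma$-spectra to finite $G$-spectra by
$$\Psi(Y)=G_+\sm_N(eS^0\sm\mathrm{inf}\,Y),$$
where $\mathrm{inf}$ denotes inflation from $\Gamma$ to $N$.

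\begin{lemma}\label{lem:psi}
If $H$ is not conjugate to a member of $\Omega$ then $\Phi^H\Psi(Y)\simeq0$. If $H\in\Omega$, with image $B$ in $A$, then the following hold.

(i) If $\Phi^BY\simeq0$ then $\Phi^H\Psi(Y)\simeq0$. If $Y$ is a summand of $S^0$ with $\Phi^BY\simeq S^0$, then $H_*(\Phi^H\Psi(Y))$ is one dimensional.

(ii) Smashing $Y$ with a complex representation sphere does not change the dimension of $H_*(\Phi^H\Psi(Y))$.

(iii) A composite of more than $\dim G$ maps, each zero on $H_*(\Phi^B-)$, is zero on $H_*(\Phi^H\Psi-)$.
\end{lemma}

\begin{proof}
Let $Q$ be the identity component of the centralizer of $H$. The manifold $(G/N)^H$ is a finite union of $Q$-orbits, and $\Phi^H\Psi(Y)$ is the corresponding wedge. Because of the idempotent $e$, only points $gN$ with $g^{-1}Hg\in\Omega$ contribute. This gives the first statement.

Suppose $H\in\Omega$. The contributing points correspond to the conjugates of $D$ of the form $\widehat{HS_1}$, where $S_1$ is a maximal torus of $Q$. Such a conjugate determines $S_1$ as the identity component of its centre. All maximal tori of $Q$ are conjugate, so these points form the single orbit $Q/N_Q(S)$, and
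$$\Phi^H\Psi(Y)\simeq Q_+\sm_{N_Q(S)}\Phi^BY.$$
Part (i) follows because $Q/N_Q(S)$ has the rational homology of a point, and (ii) is the Thom isomorphism. For (iii), a cell structure on $Q/N_Q(S)$ gives a filtration, natural in $Y$, with at most $\dim G+1$ layers. Each layer is a wedge of suspensions of $\Phi^BY$, so each of the given maps lowers the induced filtration of homology.
\end{proof}

\subsection{The multiplier $2^r$}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
As before, we may suppose $f$ is the indicator function of a set $Z$. By Lemma \ref{lem:cts}, choose $U$ so that membership of $Z$ depends only on $U^H$. It suffices to construct, for each conjugacy class of $D$, a finite spectrum with the required homology at the conjugates of members of $\Omega$ and with trivial geometric fixed points elsewhere. We then take the wedge of these.

Let $Z_A$ be the set of subgroups of $A$ whose inverse images lie in $Z$. By Lemma \ref{lem:omega} (i), a subgroup $H\in\Omega$ lies in $Z$ if and only if its image $B$ lies in $Z_A$.

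We check that $Z_A$ is finitely generated. It is $\Gamma$-invariant and closed under passage to cotoral subgroups, and membership depends only on the saturation $\overline B$ of $B$ in $A$ with respect to $U^{D'}$. Each $B$ is cotoral in $B\cdot(\overline B)^0$, which has the same saturation, and there are finitely many subgroups of this form.

Let $s=\dim A$. We construct finite $\Gamma$-spectra $Y_s,\ldots,Y_0$ with these properties:
\begin{itemize}
\item $\gI(Y_i)$ is finitely generated and contains $Z_A$, and its other members have dimension at most $i$;
\item $\dim H_*(\Phi^H\Psi(Y_i))=2^{s-i}$ for every $H\in\Omega$ whose image lies in $\gI(Y_i)$.
\end{itemize}
Let $Y_s$ be the summand of $S^0$ with geometric isotropy $\sub(A)$, inflated from the finite group $\pi_0\Gamma$. It has the second property by Lemma \ref{lem:psi} (i).

Given $Y_i$ with $i\geq1$, take the map $\phi$ of Lemma \ref{lem:cut} (i). Let $Y_{i-1}$ be the cone on its $k$-fold iterate, where $k>\dim G$. Then $\gI(Y_{i-1})=Z_1$. On this set the dimension doubles, by Lemma \ref{lem:psi} (ii) and (iii).

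Finally, let $Y'$ be the summand of $Y_0$ given by Lemma \ref{lem:cut} (ii). For $H\in\Omega$, the homology of $\Phi^H\Psi(Y')$ has dimension $2^s$ if $H\in Z$ and is zero otherwise. A wedge of $2^{r-s}$ copies of $\Psi(Y')$ is the spectrum we need.
\end{proof}

\section{Examples}\label{sec:examples}
We spell out the conditions for three groups of rank one, and then describe what happens at the boundary.

\subsection{The circle group}
For $G=SO(2)$, the rational conditions are that $f(C_n)\geq f(G)$, with equality for all but finitely many $n$. Theorem \ref{thm:rational} realizes $2f$. The factor is needed, because all the fixed point spectra have the same Euler characteristic. In characteristic $p$, condition (F) says that $f(C_n,p)\geq f(C_{np},p)$.

\subsection{The orthogonal group $O(2)$}
Continuity says that $f(C_n,p)=f(SO(2),p)$ and $f(D_{2n},p)=f(O(2),p)$ for large $n$. For odd $p$, condition (F) involves only the cyclic subgroups, so the values at the dihedral subgroups are constrained only by (C) and (U). For $p=2$, condition (F) consists of
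$$f(C_n,2)\geq f(C_{2n},2),\qquad f(C_n,2)\geq f(D_{2n},2)\geq f(D_{4n},2),$$
together with their limit $f(SO(2),2)\geq f(O(2),2)$. By Theorem \ref{thm:main} there are no other homogeneous relations.

\subsection{The rotation group $SO(3)$}
The whole group and the icosahedral group are perfect and self-normalizing, and their conjugacy classes are isolated. They therefore take no part in (F). Up to a common factor, the Betti numbers of their fixed sets can be chosen independently of each other and of those for all other subgroups.

\subsection{The boundary}\label{subsec:boundary}
The constant $C$ of Theorem \ref{thm:exact} cannot be dispensed with. Let $G=(\Z/2)^r$, and let $f$ take the value $c>0$ at $(1,2)$ and vanish elsewhere. This function is admissible, and it satisfies (P) when $c$ is even. If $f=b_A$, the mod $2$ chains on $A$ are equivalent to a bounded complex of free $\mathbb{F}_2G$-modules. VandeBogert's proof of Carlsson's conjecture \cite[Corollary C]{VdB} then gives $c\geq2^r$.

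For a torus of rank $r$ and the indicator function of the trivial subgroup, Theorem \ref{thm:rational} gives the value $2^r$, which is attained by $G_+$. Halperin conjectured \cite{Halperin} that no smaller total Betti number occurs for an almost free action on a space. Iyengar and Walker \cite{IW} showed that the algebraic analogue fails for $r\geq8$. The results above confine all such questions to within a bounded distance of the faces of the admissible cone, for each partition into strata, but they do not answer them.

\end{document}
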